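# Odd moments of the Hardy–Littlewood singular series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_k(h)$ be the Montgomery–Soundararajan sum of centred $k$-term singular series. We prove an asymptotic formula for $R_k(h)$ for every odd $k\ge5$. This settles a conjecture of Lemke Oliver–Soundararajan and Kuperberg, in the precise form proposed by de la Bretèche. For even $k$ we improve the error exponent from $k/2-1/(7k)$ to $(k-1)/2$. Both results are unconditional. Following Freiberg, we encode all the singular-series sums in the generating function of one finite random sieve. We then show that the $k$th coefficient of its logarithm is $O(h^{k/3+\varepsilon})$ for $k\ge3$.

## 1. Introduction

Let $h\ge2$ be an integer and $[h]=\{1,\dots,h\}$. For a finite set $\mathcal D$ of integers, occupying $\nu_p(\mathcal D)$ classes modulo $p$, put
$$
\mathfrak S(\mathcal D)=\prod_p\Big(1-\frac{\nu_p(\mathcal D)}p\Big)\Big(1-\frac1p\Big)^{-|\mathcal D|},\qquad
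\mathfrak S_0(\mathcal D)=\sum_{\mathcal J\subseteq\mathcal D}(-1)^{|\mathcal D\setminus\mathcal J|}\mathfrak S(\mathcal J).
$$
Under the Hardy–Littlewood conjectures, the moments of primes in short intervals are governed by
$$
R_k=R_k(h)=\sum_{\substack{d_1,\dots,d_k\in[h]\\ \text{distinct}}}\mathfrak S_0(\{d_1,\dots,d_k\}).
$$
Write $\mu_k=1\cdot3\cdots(k-1)$ for even $k$, with $\mu_0=1$, and $\mu_k=0$ for odd $k$. Implied constants may depend on $k$ and on $\varepsilon>0$, which is arbitrary.

### Previous results

With $A=2-\gamma-\log2\pi$, a theorem of Goldston [G] gives (see [MS, (16)])
$$
R_2=-h\log h+Ah+O(h^{1/2+\varepsilon}).\tag{1.1}
$$
Building on Montgomery and Vaughan [MV], Montgomery and Soundararajan [MS, Theorem 2] proved
$$
R_k=\mu_k(-h\log h+Ah)^{k/2}+O(h^{k/2-1/(7k)+\varepsilon}).\tag{1.2}
$$
For odd $k$ this is only an upper bound. Lemke Oliver and Soundararajan [LOS] and Kuperberg [K, Conjecture 1.1] conjectured that
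$$
|R_k|\asymp h^{(k-1)/2}(\log h)^{(k+1)/2}\qquad(k\ge3\text{ odd},\ h\to\infty).\tag{1.3}
$$
Kuperberg proved $R_3\ll h(\log h)^5$. Bloom and Kuperberg [BK] proved $R_k\ll h^{(k-1)/2}(\log h)^{O_k(1)}$ for all odd $k$. De la Bretèche [B, Theorem 1.1] settled the case $k=3$:
$$
R_3=\frac94h(\log h)^2\Big(1+O\Big(\frac{(\log\log h)^{12}}{\log h}\Big)\Big)\qquad(h\ge3).\tag{1.4}
$$
(The constant is quoted as $9/2$ in [BK]. We use the value in the current version of [B].)

De la Bretèche also predicted that, for odd $k$, the main contribution comes from splitting the $k$ indices into one triple and $(k-3)/2$ pairs. This led him to conjecture an asymptotic formula [B, Conjecture 1.2]. To my knowledge, neither the upper nor the lower bound in (1.3) was known for any odd $k\ge5$.

### New results

**Theorem 1.** For odd $k\ge5$,
$$
R_k=\binom k3\mu_{k-3}\,R_3\,R_2^{(k-3)/2}+O\big(h^{(k-1)/2-1/3+\varepsilon}\big).
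$$
For even $k\ge4$,
$$
R_k=\mu_kR_2^{k/2}+O\big(h^{k/2-2/3+\varepsilon}\big).
$$

**Corollary 2.** De la Bretèche's conjecture holds, and hence so does (1.3). Precisely, for every fixed $\ell\ge1$ and all $h\ge3$,
$$
R_{2\ell+1}(h)=(-1)^{\ell-1}\frac34\,\ell(2\ell+1)\mu_{2\ell}\,h^\ell(\log h)^{\ell+1}\Big(1+O_\ell\Big(\frac{(\log\log h)^{12}}{\log h}\Big)\Big).
$$
For even $k$, the error term in (1.2) can be replaced by $O(h^{(k-1)/2+\varepsilon})$.

The method also applies to reduced residues. For squarefree $q$ put $P=\phi(q)/q$, and
$$
Y(n)=\#\{d\in[h]:(n+d,q)=1\},\qquad M_k=\frac1q\sum_{n\bmod q}(Y(n)-hP)^k .
$$
Bloom and Kuperberg bound $M_k$ for odd $k$ and leave open the problem of an asymptotic formula [BK, §1.1].

**Theorem 3.** Uniformly for all squarefree $q$ and all $h$ with $\lambda:=hP\ge1$,
$$
M_k=\binom k3\mu_{k-3}M_3M_2^{(k-3)/2}+O(\lambda^{(k-1)/2-1/3+\varepsilon})\qquad(k\ge5\text{ odd}),
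$$
$$
M_k=\mu_kM_2^{k/2}+O(\lambda^{k/2-2/3+\varepsilon})\qquad(k\ge4\text{ even}).
$$
If $q=\prod_{p\le y}p$ with $y\ge h$, and $\lambda\to\infty$, then for odd $k\ge3$
$$
M_k\sim\binom k3\mu_{k-3}\,\lambda^{(k-1)/2}(1-P\log h)^{(k-3)/2}\big(1-\tfrac32P\log h\big)^2 .
$$

For general $q$ this reduces the odd moments to $M_2$ and $M_3$. We do not evaluate $M_3$ for general $q$.

De la Bretèche [B] derived the next formula from the Hardy–Littlewood conjecture together with his own conjecture. Only the first assumption is now needed. This is the only conditional result in the paper.

**Theorem 4.** Fix an odd $k\ge3$ and $\delta>0$. Let $N\to\infty$, with $h/\log N\to\infty$ and $h\le N^{1/(k+1)-\delta}$. Suppose that
$$
\sum_{n\le x}\prod_{d\in\mathcal D}\Lambda(n+d)=\mathfrak S(\mathcal D)x+O(N^{1/2+\varepsilon})
$$
uniformly for $0\le x\le N$ and $\mathcal D\subseteq[h]$ with $|\mathcal D|\le k$. Then
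$$
\frac1N\sum_{n\le N}(\psi(n+h)-\psi(n)-h)^k\sim\binom k3\mu_{k-3}\,h^{(k-1)/2}\Big(\log\frac Nh\Big)^{(k-3)/2}\Big(\log\frac N{h^{3/2}}\Big)^2 .
$$

The arithmetic input is a bound for sums of fractions. Call a tuple $(\alpha_1,\dots,\alpha_k)$ of nonzero elements of $\mathbb Q/\mathbb Z$ **unpaired** if $\sum_i\alpha_i=0$ and $\alpha_i+\alpha_j\ne0$ for all $i\ne j$.

**Theorem 5.** Let $k\ge3$ and $1\le n\le Q$. The number of unpaired $k$-tuples whose entries have the form $a/r$ with $|a|\le n$ and $1\le r\le Q$ is $O(n^{2k/3}Q^{k/3+\varepsilon})$.

For odd $k$, the bound of [BK, Theorem 3], which counts all solutions, is $n^{(k+1)/2}Q^{(k-1)/2}(\log Q)^{O(1)}$. The symmetric equation in unit fractions is studied in [KK]. The exponent $k/3$ is best possible when $3\mid k$: concatenate triples $(\frac1x,-\frac1{2x},-\frac1{2x})$ with $Q/4<x\le Q/2$.

### Method and credit

Freiberg [F, §6] treats alternating sums of singular series by writing the singular-series sums as factorial moments of the number of survivors of a finite random sieve. One generating function then represents the whole alternating sum, and low moments determine its main terms. He uses this to find the second-order term in Gallagher's Poisson law. The probabilistic reading of the singular series also appears in [BFT], and its link with reduced residues in [MS].

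We apply this idea to $R_k$, which is also an alternating sum of singular series. Here the terms cancel from size $h^k$ down to about $h^{(k-1)/2}$, so we need much stronger control of the higher-order terms than in [F]. Sections 3–5 provide it.

As in [BK], we count fractions using relative greatest common divisors and the spacing of rationals. The new point is to reveal the fractions one at a time, in an order supplied by Lemma 8. That lemma uses a random ordering, a device familiar from target set selection in graphs [ABW].

Apart from Mertens' estimates and the divisor bound, the only quoted results used are (1.1) and (1.4). Theorems 1 and 5 use neither.

## 2. The finite sieve

Let $q$ be squarefree, or let $q=\infty$, with the convention that every prime divides $\infty$. Let $\mathfrak S_q$ be the product defining $\mathfrak S$, restricted to $p\mid q$. Define $S_j(q)$ and $K_j(q)$ by the formal identities
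$$
\mathcal G_q(z)=\sum_{\mathcal D\subseteq[h]}\mathfrak S_q(\mathcal D)z^{|\mathcal D|}=\sum_{j\ge0}S_j(q)\frac{z^j}{j!}=\exp\Big(\sum_{j\ge1}K_j(q)\frac{z^j}{j!}\Big).
$$
Thus $K_1(q)=h$.

For finite $q$, choose $n$ uniformly modulo $q$. The probability that $(n+d,q)=1$ for all $d\in\mathcal D$ is $P^{|\mathcal D|}\mathfrak S_q(\mathcal D)$. Summing over $\mathcal D$ gives the identity underlying [F, §6]:
$$
\mathcal G_q(z)=\mathbb E\,(1+z/P)^Y.\tag{2.1}
$$

Let $\lambda\ge1$ be a parameter. Call a formal series $\sum_{j\ge1}b_jz^j/j!$ **$\lambda$-tame** if
$$
b_j\ll_{j,\varepsilon}\lambda^{\max(1,\,j/3)+\varepsilon}\qquad\text{for all }j\ge1,\ \varepsilon>0 .
$$
Tameness is preserved by addition. It is also preserved by substituting for $z$ a series with zero constant term and $j$th coefficient $O_{j,\varepsilon}(\lambda^\varepsilon)$, since the new $j$th coefficient involves only $b_1,\dots,b_j$.

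Our central estimate, proved in Section 5, is the following.

**Theorem 6.** The series $\log\mathcal G_q(z)$ is $h$-tame, uniformly in $q$, including $q=\infty$.

We shall use the standard moment–cumulant formulas. If $\sum_{k\ge0}a_kz^k/k!=\exp(\sum_{j\ge1}b_jz^j/j!)$, then
$$
a_k=\sum_{\mathcal P}\prod_{B\in\mathcal P}b_{|B|},\qquad
b_k=\sum_{\mathcal P}(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!\prod_{B\in\mathcal P}a_{|B|},\tag{2.2}
$$
where $\mathcal P$ runs over the set partitions of $[k]$.

**Lemma 7.** Suppose that $\sum b_jz^j/j!$ is $\lambda$-tame and $b_1=0$. Then $a_2=b_2$, $a_3=b_3$, and
$$
a_k=\binom k3\mu_{k-3}a_3a_2^{(k-3)/2}+O(\lambda^{k/2-5/6+\varepsilon})\qquad(k\ge5\text{ odd}),
$$
$$
a_k=\mu_ka_2^{k/2}+O(\lambda^{k/2-2/3+\varepsilon})\qquad(k\ge4\text{ even}).
$$

*Proof.* Only partitions without singletons contribute to $a_k$. Suppose exactly $s$ elements lie in blocks of size at least $3$. Then $s\equiv k\pmod 2$, and the partition contributes
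$$
\ll\lambda^{(k-s)/2+s/3+\varepsilon}=\lambda^{k/2-s/6+\varepsilon}.
$$
The cases $s=0$ and $s=3$ give the main terms. Otherwise $s\ge4$ for even $k$, and $s\ge5$ for odd $k$. ∎

## 3. An ordering lemma

Let $k\ge3$, and give each $I\subseteq[k]$ with $|I|\ge2$ a weight $x_I\ge0$. For $S\subseteq[k]$, let $\partial(S)$ be the total weight of the sets $I$ that meet both $S$ and its complement. For $i\notin T\subseteq[k]$ put
$$
m(i,T)=\sum_{I\ni i}x_I\big(\mathbf 1[I\cap T\ne\emptyset]+\mathbf 1[I\setminus\{i\}\subseteq T]\big).
$$
This is nondecreasing in $T$. Write $t_+=\max(t,0)$.

**Lemma 8.** Let $\theta_1,\dots,\theta_k\in[0,1]$ satisfy
$$
\partial(\{i\})\ge\theta_i,\qquad\partial(\{i,j\})\ge\min(\theta_i,\theta_j)\quad(i\ne j).
$$
Then $[k]$ has a linear ordering such that, with $T_i$ the set of predecessors of $i$,
$$
\sum_i\big(\theta_i-m(i,T_i)\big)_+\le\frac k3 .
$$

*Proof.* Call the $i$th summand the *cost* of $i$, and put $d_i=\partial(\{i\})=\sum_{I\ni i}x_I$.

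Call a nonempty set a *cluster* if it can be listed as $i_1,\dots,i_s$ with
$$
m(i_t,\{i_1,\dots,i_{t-1}\})\ge\theta_{i_t}\qquad(2\le t\le s).
$$
Singletons are clusters. Choose a partition of $[k]$ into as few clusters as possible, and call these the *parts*. If $\{i\}$ and $B$ are different parts, then
$$
m(i,B)<\theta_i,\tag{3.1}
$$
since otherwise $B\cup\{i\}$ would be a cluster.

Give the parts independent uniform labels in $[0,1]$ and order them by label. Keep the elements of each part consecutive, in a fixed internal order chosen below. The cost of a part does not depend on the internal orders of the other parts. It therefore suffices to show that each part $B$ has expected total cost at most $|B|/3$.

**Parts of size at least 3.** Use the order in the definition of a cluster. By monotonicity only the first element can have positive cost, and that cost is at most $1$.

**Parts of size 2.** Let the part be $\{i,j\}$, with $\theta_i\ge\theta_j$. Put
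$$
a=m(i,\{j\})=m(j,\{i\})=2x_{\{i,j\}}+\sum_{I\supsetneq\{i,j\}}x_I .
$$
Since the part is a cluster, $a\ge\theta_j$. For $v\in\{i,j\}$ put
$$
t_v=2d_v-a=2\sum_{I\cap\{i,j\}=\{v\}}x_I+\sum_{I\supsetneq\{i,j\}}x_I .
$$
Then $t_i+t_j=2\partial(\{i,j\})\ge2\theta_j$.

Let $T$ and $T'$ be the unions of the parts before and after $\{i,j\}$. A set $I$ with $I\cap\{i,j\}=\{v\}$ contributes exactly $2x_I$ to $m(v,T)+m(v,T')$. A set $I\supsetneq\{i,j\}$ contributes at least $x_I$. Hence $m(v,T)+m(v,T')\ge t_v$.

The sets $T$ and $T'$ have the same distribution. So if $v$ is placed first in its part, its expected cost is
$$
\theta_v-\tfrac12\mathbb E\big[\min(\theta_v,m(v,T))+\min(\theta_v,m(v,T'))\big]\le\theta_v-\tfrac12\min(\theta_v,t_v).\tag{3.2}
$$

- If $t_i\ge\frac23\theta_i$, place $i$ first. By (3.2) its expected cost is at most $\frac23\theta_i\le\frac23$. The cost of $j$ is zero, because $a\ge\theta_j$.
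- If $t_i<\frac23\theta_i$, place $j$ first. The cost of $i$ is zero, because $a=2d_i-t_i\ge\theta_i$. Also $t_j\ge2\theta_j-\frac23$. By (3.2) the expected cost of $j$ is at most $\max(\theta_j/2,\ \theta_j-t_j/2)\le\frac12$.

**Parts of size 1.** Let the part be $\{i\}$. We may assume $\theta_i>0$, so that $d_i>0$. For $I\ni i$, let $J(I)$ be the nonempty set of parts meeting $I\setminus\{i\}$. The numbers
$$
\pi_J=\frac1{d_i}\sum_{I\ni i,\ J(I)=J}x_I
$$
form a probability distribution on nonempty sets $J$ of parts other than $\{i\}$.

Let $\xi_J=1$ if all parts in $J$ precede $i$, let $\xi_J=-1$ if they all follow $i$, and let $\xi_J=0$ otherwise. With $\xi=\sum_J\pi_J\xi_J$, we have $m(i,T_i)=d_i(1+\xi)$. Since $d_i\ge\theta_i$ and $1+\xi\ge0$, the cost of $i$ is at most $\theta_i(-\xi)_+\le(-\xi)_+$. Reversing the order of the parts changes the sign of $\xi$, so the expected cost is at most $\frac12\mathbb E|\xi|$. It remains to prove that $\mathbb E|\xi|\le\frac23$.

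For any other part $B$ we have $m(i,B)=d_i(\pi_{\{B\}}+\sum_{J\ni B}\pi_J)$. By (3.1) this is less than $d_i$, so
$$
\pi_{\{B\}}<\sum_{J\not\ni B}\pi_J.\tag{3.3}
$$
We claim that $\xi$ is a convex combination, with deterministic coefficients, of variables of two types:
$$
\text{(a) }\ \xi_J\ \text{ with }|J|\ge2;\qquad\text{(b) }\ \tfrac12(\xi_{\{B\}}+\xi_J)\ \text{ with }B\notin J .
$$
Put $\Sigma=\sum_B\pi_{\{B\}}$.

- Suppose every $\pi_{\{B\}}\le\Sigma/2$. Lay these masses out as consecutive half-open arcs on a circle of length $\Sigma$. Antipodal points lie in different arcs, so pairing them uses all the singleton mass in terms of type (b).
- Suppose some $\pi_{\{B\}}>\Sigma/2$. Pair this mass first with all the other singleton mass. Pair what remains of it with mass from sets $J\not\ni B$ of size at least $2$. By (3.3) there is enough.

In both cases the unused mass is of type (a). This proves the claim.

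Let $n=|J|$. For type (a), $\mathbb E|\xi_J|=2/(n+1)\le\frac23$. For type (b), we have $|\xi_{\{B\}}+\xi_J|=1+\xi_{\{B\}}\xi_J$, since $\xi_{\{B\}}=\pm1$. Conditioning on the label $u$ of $\{i\}$ gives
$$
\mathbb E\,\xi_{\{B\}}\xi_J=\int_0^1(2u-1)\big(u^n-(1-u)^n\big)\,du=\frac{2n}{(n+1)(n+2)}\le\frac13 ,
$$
where the last step is $(n-1)(n-2)\ge0$. So both types have mean absolute value at most $\frac23$. The triangle inequality gives $\mathbb E|\xi|\le\frac23$. ∎

## 4. Counting unpaired tuples

For nonzero $\alpha\in\mathbb Q/\mathbb Z$, let $r(\alpha)$ be its reduced denominator and $\|\alpha\|$ its distance from $0$. In this section $h\ge2$ may be any real number. Put
$$
H(\alpha)=\min(h,\|\alpha\|^{-1}),\qquad w(\alpha)=\frac{H(\alpha)}{r(\alpha)} .
$$
Since $1/r(\alpha)\le\|\alpha\|\le\frac12$, we have $2\le H(\alpha)\le r(\alpha)$ and $w(\alpha)\le1$. Let $\tau$ be the divisor function.

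**Proposition 9.** Let $k\ge3$, $Z\ge2$ and $D\ge1$. Summing over unpaired $k$-tuples with $r(\alpha_i)\le Z$ and $\tau(r(\alpha_i))\le D$ for all $i$, we have
$$
\sum\prod_{i=1}^kw(\alpha_i)\ll(D\log2Z)^{O_k(1)}h^{k/3}.
$$

*Proof.* **Step 1: relative greatest common divisors.** Given a tuple, write $r_i=r(\alpha_i)$. For each prime power $p^e$ with $e\ge1$, let $I(p^e)=\{i:p^e\mid r_i\}$. For nonempty $I\subseteq[k]$ put
$$
g_I=\prod_{p^e:\ I(p^e)=I}p .
$$
For fixed $p$ the sets $I(p^e)$ are nested. Hence $(g_I,g_J)=1$ unless one of $I,J$ contains the other.

Let $L_S=\operatorname{lcm}(r_i:i\in S)$. Comparing the exponents of each prime gives
$$
r_i=\prod_{I\ni i}g_I,\qquad\Delta(S):=\gcd(L_S,L_{[k]\setminus S})=\prod_{I\text{ meets }S\text{ and }[k]\setminus S}g_I .
$$
Since $\sum_{i\in S}\alpha_i=-\sum_{i\notin S}\alpha_i$, we have
$$
\Delta(S)\sum_{i\in S}\alpha_i=0\quad\text{in }\mathbb Q/\mathbb Z.\tag{4.1}
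$$
Taking $S=\{i\}$ shows that $g_{\{i\}}=1$. From now on all index sets $I$ have $|I|\ge2$.

**Step 2: choosing the order.** Divide the tuples into $(\log2Z)^{O_k(1)}$ boxes according to the dyadic ranges of all the $g_I$ and $H(\alpha_i)$. Fix a nonempty box and a reference tuple in it. Denote its values of $g_I$ and $H(\alpha_i)$ by $G_I$ and $H_i$. Define $x_I\ge0$ and $\theta_i\in[0,1]$ by
$$
h^{x_I}=G_I,\qquad h^{\theta_i}=H_i/2 .
$$
For the reference tuple, $h^{\partial(S)}=\Delta(S)$. By (4.1), this is at least $\|\sum_{i\in S}\alpha_i\|^{-1}$ whenever the sum is nonzero. Since the tuple is unpaired,
$$
0<\|\alpha_i\|\le\frac1{H_i},\qquad0<\|\alpha_i+\alpha_j\|\le\frac2{\min(H_i,H_j)}\quad(i\ne j).
$$
Thus the hypotheses of Lemma 8 hold. Relabel the indices so that the order it provides is $k,k-1,\dots,1$. Then $T_i=\{i+1,\dots,k\}$.

For any tuple in the box, put
$$
b_i=\prod_{\max I=i}g_I,\qquad f_i=\prod_{\min I=i}g_I,\qquad
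c_i=\prod_{\substack{I\ni i\\ \min I<i<\max I}}g_I,\qquad
u_i=\prod_{\substack{I\not\ni i\\ \min I<i<\max I}}g_I .
$$
Then
$$
r_i=b_ic_if_i,\qquad\Delta(\{1,\dots,i\})=u_ic_if_i,\qquad(b_i,u_i)=1.\tag{4.2}
$$
For the last assertion, let $I$ occur in $b_i$ and $J$ in $u_i$. Then $i\in I\setminus J$ and $\max J\in J\setminus I$, so $I$ and $J$ are not nested.

Let $B_i,C_i,F_i$ be the values of $b_i,c_i,f_i$ for the reference tuple. The definitions give
$$
\prod_iB_i=\prod_IG_I=\prod_iF_i,\qquad C_iF_i^2=h^{m(i,T_i)}.\tag{4.3}
$$

**Step 3: counting the tuples in the box.** At stage $i=1,\dots,k$ we reveal $\alpha_i$ and all the $g_I$ with $\min I=i$. The earlier stages determine $\alpha_1,\dots,\alpha_{i-1}$ and $b_i,c_i,u_i$.

Consider two tuples in the box that agree at all earlier stages. Let their values at stage $i$ be $\alpha_i,f_i$ and $\alpha_i',f_i'$. By (4.2), the difference $\alpha_i-\alpha_i'$ is annihilated by $b_ic_if_if_i'$. It is also the difference of the two sums $\alpha_1+\dots+\alpha_i$, so by (4.1) and (4.2) it is annihilated by $u_ic_if_if_i'$. As $(b_i,u_i)=1$, it is annihilated by $c_if_if_i'$.

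Distinct possible values of $\alpha_i$ are therefore separated by $\gg1/(C_iF_i^2)$. They all satisfy $\|\alpha_i\|\le2/H_i$, so there are $O(1+C_iF_i^2/H_i)$ of them. Given $\alpha_i$, the $g_I$ with $\min I=i$ all divide $r_i$, so they can be chosen in at most $D^{2^k}$ ways.

Every tuple in the box has $w(\alpha_i)\ll H_i/(B_iC_iF_i)$. By (4.3), the box contributes
$$
\ll D^{k2^k}\prod_i\frac{H_i}{B_iC_iF_i}\Big(1+\frac{C_iF_i^2}{H_i}\Big)
=D^{k2^k}\prod_i\Big(1+\frac{H_i}{C_iF_i^2}\Big)
\ll D^{k2^k}\,h^{\sum_i(\theta_i-m(i,T_i))_+}.
$$
The last exponent is at most $k/3$ by Lemma 8. Summing over the boxes completes the proof. ∎

*Proof of Theorem 5.* Take $h=2Q/n$. Every fraction allowed in the theorem has $w(\alpha)\ge1/n$. Apply Proposition 9 with $Z=2Q$ and the divisor bound. The number of tuples is then $\ll n^k(Q/n)^{k/3}Q^\varepsilon$. ∎

## 5. Proof of Theorem 6

In §5.1 and §5.2 we assume that $q$ is finite and that its prime factors are at most $y=h^c$, for a fixed $c\ge1$. Implied constants may depend on $c$. By Mertens' estimate, $P^{-1}\ll\log y\ll h^\varepsilon$. Let $\Omega$ be the set of nonzero elements of $q^{-1}\mathbb Z/\mathbb Z$.

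### 5.1. Two sums over $\Omega$

First, comparing the inner sum with an integral,
$$
\sum_{\alpha\in\Omega}w(\alpha)^2\le\sum_{r\mid q}2\sum_{a\ge1}\min\Big(\frac hr,\frac1a\Big)^2\le\sum_{r\mid q}\frac{4h}r\le\frac{4h}P\ll h^{1+\varepsilon}.\tag{5.1}
$$

Next, let $U_k$ be the sum of $\prod_iw(\alpha_i)$ over the unpaired tuples in $\Omega^k$. Thus $U_0=1$ and $U_1=U_2=0$. We claim that
$$
U_k\ll h^{k/3+\varepsilon}.\tag{5.2}
$$

Let $k\ge3$ and $L\mid q$. Consider the tuples with sum zero whose denominators have least common multiple $L$. For each $p\mid L$ there are fewer than $2^k$ choices for the nonempty set $I=\{i:p\mid r(\alpha_i)\}$. There are then at most $p^{|I|-1}$ choices for the $p$-components of the $\alpha_i$, since these sum to zero. By the Chinese remainder theorem, such tuples have total weight at most
$$
h^k\sum\prod_i\frac1{r(\alpha_i)}\le h^k\prod_{p\mid L}\frac{2^k}p .
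$$
Put $Z=h^{k\log y}$ and $D=h^\eta$, with $\eta>0$ fixed. If $L>Z$ or $\tau(L)>D$, then $h^k\le L^{1/\log y}\tau(L)^{k/\eta}$. The total contribution of these $L$ is therefore at most
$$
\prod_{p\le y}\Big(1+\frac{e\,2^{k+k/\eta}}p\Big)\ll(\log y)^{O_{k,\eta}(1)}.
$$
Proposition 9 applies to all remaining tuples. Since $\log2Z\ll(\log h)^2$, taking $\eta$ small in terms of $k$ and $\varepsilon$ proves (5.2).

### 5.2. Removing the Gaussian part

Put $X=Y/P-h$ and $\mathrm e(t)=\exp(2\pi it)$. We have
$$
\mathbf 1_{(n,q)=1}=P\sum_{r\mid q}\frac{\mu(r)}{\phi(r)}\sum_{\substack{a\bmod r\\(a,r)=1}}\mathrm e(an/r).
$$
Indeed, both sides are multiplicative in $q$, and the identity is immediate for prime $q$. Therefore
$$
X=\sum_{\alpha\in\Omega}\widehat X(\alpha)\,\mathrm e(\alpha n),\qquad
\widehat X(\alpha)=\frac{\mu(r(\alpha))}{\phi(r(\alpha))}\sum_{d=1}^h\mathrm e(\alpha d),\qquad|\widehat X(\alpha)|\le\frac{w(\alpha)}P .
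$$
By orthogonality,
$$
\mathbb EX^j=\sum_{\alpha_1+\dots+\alpha_j=0}\ \prod_i\widehat X(\alpha_i).\tag{5.3}
$$
In particular $\mathbb EX=0$, and $\sigma^2:=\mathbb EX^2\ll h^{1+\varepsilon}$ by (5.1).

Define the Hermite (Wick) moments $W_k$ by
$$
e^{-\sigma^2t^2/2}\,\mathbb Ee^{tX}=\sum_{k\ge0}W_k\frac{t^k}{k!}.
$$
Equivalently, $W_k=\sum_{\mathcal M}(-\sigma^2)^{|\mathcal M|}\,\mathbb EX^{k-2|\mathcal M|}$. Here $\mathcal M$ runs over the matchings of $[k]$, that is, over all sets of disjoint pairs. We shall show that
$$
W_k\ll h^{k/3+\varepsilon}.\tag{5.4}
$$

For $\boldsymbol\alpha\in\Omega^k$, let $\Gamma(\boldsymbol\alpha)$ be the graph on $[k]$ that joins distinct $i,j$ when $\alpha_i+\alpha_j=0$. Expanding each moment, including each factor $\sigma^2$, by (5.3) gives
$$
W_k=\sum_{\alpha_1+\dots+\alpha_k=0}\ \prod_i\widehat X(\alpha_i)\sum_{\mathcal M\subseteq\Gamma(\boldsymbol\alpha)}(-1)^{|\mathcal M|}.
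$$
The inner sum is $O_k(1)$. It vanishes if some component of $\Gamma(\boldsymbol\alpha)$ is a single edge, because adding or deleting that edge is a sign-reversing involution on the matchings.

Consider a tuple with no such component. Choose a maximal matching $\mathcal M$ in $\Gamma(\boldsymbol\alpha)$, and let $J$ be the set of unmatched indices. The tuple $(\alpha_j)_{j\in J}$ has sum zero, and it is unpaired by maximality.

Call $\{\alpha_i,-\alpha_i\}$ the *class* of $i$. The two ends of an edge have the same class. No edge of $\mathcal M$ is a component, so its class also occurs in $J$ or on another edge of $\mathcal M$. Hence the number $s$ of classes that occur in the tuple but not in $J$ is at most $|\mathcal M|/2$.

Let $\beta_1,\dots,\beta_s$ represent those classes. Given $\mathcal M$, $(\alpha_j)_{j\in J}$ and the $\beta_l$, there are $O_k(1)$ possible tuples. Since $w\le1$, each satisfies
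$$
\prod_iw(\alpha_i)\le\prod_{j\in J}w(\alpha_j)\prod_{l\le s}w(\beta_l)^2 .
$$
By (5.1) and (5.2),
$$
W_k\ll P^{-k}\sum_{j+2m=k}U_j\Big(1+\sum_{\beta\in\Omega}w(\beta)^2\Big)^{m/2}\ll\sum_{j+2m=k}h^{j/3+m/2+\varepsilon}\ll h^{k/3+\varepsilon}.
$$
This proves (5.4).

By (2.2) and (5.4), the series
$$
\log\mathbb Ee^{tY/P}=ht+\frac{\sigma^2t^2}2+\log\sum_{k\ge0}W_k\frac{t^k}{k!}
$$
is $h$-tame. Substitute $t=P\log(1+z/P)$, whose $j$th coefficient is $(-1)^{j-1}P^{1-j}/j\ll_{j} h^\varepsilon$. By (2.1) the result is $\log\mathcal G_q(z)$, which is therefore $h$-tame.

### 5.3. Restoring the large primes

Now let $q$ be arbitrary, possibly $\infty$. Fix $k$ and put $y=h^{k+1}$. Let $q_1$ be the product of the primes $p\mid q$ with $p\le y$, and let $P_1=\phi(q_1)/q_1$.

If $\mathcal D\subseteq[h]$ has $j\le k$ elements and $p>y$, its Euler factor at $p$ is $(1-j/p)(1-1/p)^{-j}=1+O_k(p^{-2})$. Hence
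$$
S_j(q)=S_j(q_1)\big(1+O_k(1/y)\big),\qquad0\le S_j(q_1)\le(h/P_1)^j\qquad(j\le k).
$$
By (2.2), $K_k(q)-K_k(q_1)\ll(h/P_1)^k/y\ll1$. The required bound for $K_k(q)$ now follows from §5.2 with $c=k+1$. This proves Theorem 6. ∎

## 6. Proofs of Theorem 1 and Corollary 2

By the definition of $\mathfrak S_0$,
$$
\sum_{k\ge0}R_k\frac{z^k}{k!}=\sum_{\mathcal D\subseteq[h]}\mathfrak S_0(\mathcal D)z^{|\mathcal D|}
=\sum_{\mathcal J\subseteq[h]}\mathfrak S(\mathcal J)z^{|\mathcal J|}(1-z)^{h-|\mathcal J|}
=(1-z)^h\,\mathcal G_\infty\Big(\frac z{1-z}\Big).
$$
The logarithm of this series is
$$
h\log(1-z)+\sum_{j\ge1}\frac{K_j(\infty)}{j!}\Big(\frac z{1-z}\Big)^j.\tag{6.1}
$$
It is $h$-tame by Theorem 6, and its linear coefficient is $-h+K_1(\infty)=0$. Lemma 7 gives Theorem 1.

For Corollary 2, insert (1.1) and (1.4) into Theorem 1 and use
$$
\frac94\binom{2\ell+1}3\mu_{2\ell-2}=\frac34\,\ell(2\ell+1)\mu_{2\ell}.
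$$
The case $\ell=1$ is (1.4) itself. For even $k$, (1.1) gives $R_2^{k/2}=(-h\log h+Ah)^{k/2}+O(h^{(k-1)/2+\varepsilon})$. ∎

## 7. Reduced residues and primes

As in the thinning step of [F], we introduce a density parameter. Let $0<\rho\le1$, with $\lambda=h\rho\ge1$. Define $M_k(q,\rho)$ by
$$
\sum_{k\ge0}M_k(q,\rho)\frac{t^k}{k!}=e^{-\lambda t}\,\mathcal G_q\big(\rho(e^t-1)\big).\tag{7.1}
$$
We have $\rho K_1(q)=\lambda$. For $j\ge2$ and $\varepsilon\le1$, Theorem 6 gives
$$
\rho^jK_j(q)\ll\rho^jh^{\max(1,j/3)+\varepsilon}\le\lambda^{\max(1,j/3)+\varepsilon}.
$$
So the logarithm of (7.1) is $\lambda$-tame and has no linear term. Lemma 7 therefore applies to $a_k=M_k(q,\rho)$, uniformly in $q$ and $\rho$. Moreover,
$$
M_2(q,\rho)=\lambda+\rho^2K_2(q),\qquad M_3(q,\rho)=\lambda+3\rho^2K_2(q)+\rho^3K_3(q).\tag{7.2}
$$

**Lemma 10.** Let $q=\infty$, or $q=\prod_{p\le y}p$ with $y\ge h$. Suppose that $\lambda\to\infty$ and $u:=\rho\log h\le3/5$. Then for odd $k\ge3$, uniformly,
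$$
M_k(q,\rho)\sim\binom k3\mu_{k-3}\,\lambda^{(k-1)/2}(1-u)^{(k-3)/2}\big(1-\tfrac32u\big)^2 .
$$

*Proof.* Comparing coefficients in (6.1) gives $R_2=K_2(\infty)+h$ and $R_3=K_3(\infty)+6K_2(\infty)+4h$. By (1.1) and (1.4), for $q=\infty$ we have
$$
K_2(q)=-h\log h+O(h),\qquad K_3(q)=\big(\tfrac94+o(1)\big)h(\log h)^2.\tag{7.3}
$$

Now let $q=\prod_{p\le y}p$, and put $s=\sum_{p>y}p^{-2}\ll1/h$. Removing the Euler factors with $p>y$ gives
$$
S_j(q)=S_j(\infty)\Big(1+\binom j2s+O(h^{-2})\Big)\qquad(j=2,3).
$$
Also $S_2=K_2+h^2$ and $S_3=K_3+3hK_2+h^3$ for every $q$. It follows that $K_2(q)-K_2(\infty)\ll h$, and
$$
K_3(q)-K_3(\infty)=3s\big(K_3(\infty)+2hK_2(\infty)\big)+O(h)\ll h\log h .
$$
Thus (7.3) holds for this $q$ too.

By (7.2) and (7.3),
$$
M_2(q,\rho)=\lambda\big(1-u+o(1)\big),\qquad M_3(q,\rho)=\lambda\big((1-\tfrac32u)^2+o(1)\big).
$$
Both $1-u$ and $1-\frac32u$ are bounded away from zero. The result follows from Lemma 7. ∎

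*Proof of Theorem 3.* By (2.1), $M_k=M_k(q,P)$, so Lemma 7 gives the first two formulas. If $q=\prod_{p\le y}p$ with $y\ge h$, Mertens' theorem gives $P\log h\le e^{-\gamma}+o(1)$. Since $e^{-\gamma}<3/5$, Lemma 10 gives the last formula. ∎

*Proof of Theorem 4.* Let $j\le k$, and let $(d_1,\dots,d_j)\in[h]^j$ have set of values $\mathcal D$, with $|\mathcal D|=i$. For all but $O(N^{1/2})$ integers $n\le N$, none of the $n+d_l$ is a proper prime power. Also $\log(n+d_l)=\log n+O(h/n)$, and $h\le N^{1/4}$. Therefore
$$
\sum_{n\le N}\prod_{l\le j}\Lambda(n+d_l)=\sum_{n\le N}(\log n)^{j-i}\prod_{d\in\mathcal D}\Lambda(n+d)+O(N^{1/2+\varepsilon}).
$$
By the hypothesis and partial summation, this equals
$$
\mathfrak S(\mathcal D)\int_{\sqrt N}^N(\log x)^{j-i}\,dx+O\big((1+\mathfrak S(\mathcal D))N^{1/2+\varepsilon}\big).
$$
Sum over the tuples, using $S_i(\infty)\ll h^i$, which follows from Theorem 6 and (2.2). With ${j\brace i}$ the Stirling numbers of the second kind, we obtain
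$$
\sum_{n\le N}(\psi(n+h)-\psi(n))^j=\int_{\sqrt N}^N(\log x)^j\sum_i{j\brace i}\frac{S_i(\infty)}{(\log x)^i}\,dx+O(h^jN^{1/2+\varepsilon}).
$$
The inner sum is the coefficient of $t^j/j!$ in $\mathcal G_\infty((e^t-1)/\log x)$. The binomial theorem and (7.1) now give
$$
\sum_{n\le N}(\psi(n+h)-\psi(n)-h)^k=\int_{\sqrt N}^N(\log x)^kM_k\Big(\infty,\frac1{\log x}\Big)dx+O(h^kN^{1/2+\varepsilon}).
$$

On the range of integration, $h/\log x\to\infty$ and $\log h/\log x\le\frac12$. By Lemma 10 the integrand is uniformly asymptotic to
$$
\binom k3\mu_{k-3}\,h^{(k-1)/2}\Big(\log\frac xh\Big)^{(k-3)/2}\Big(\log\frac x{h^{3/2}}\Big)^2 .
$$
Its integral is asymptotic to $N$ times its value at $x=N$. For small $\varepsilon$ the error term is $o(Nh^{(k-1)/2})$, because $h\le N^{1/(k+1)-\delta}$. ∎
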